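\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\uExt}{\underline{\mathrm{Ext}}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\RG}{R\Gamma}

\begin{document}

\title[A Weil-\'etale topology for the multiplicative group]{A Weil-\'etale topology for the multiplicative group and for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
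\maketitle

\begin{abstract}
According to Lichtenbaum, arithmetic schemes should carry a topology in which motivic sheaves have finitely generated cohomology, related to special values of $L$-functions. We construct such a topology, in the form of a higher topos, for the sheaves represented by lattices, tori and abelian varieties over a number ring. It is obtained by base change to a single tower $W$ of smooth stacks. For a totally imaginary number ring, the cohomology of $\Z$ and of $\Gm$ is finitely generated and satisfies a duality with values in $\Z$. The cohomology of a N\'eron model is finitely generated exactly when the Tate--Shafarevich group is finite, and over such a ring it then yields the Birch and Swinnerton-Dyer quotient. Finally, the cohomology of $\Gm$ on a regular proper arithmetic surface is finitely generated exactly when the Brauer group is finite.
\end{abstract}

\section{Introduction}

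The Weil-\'etale topos of a variety over $\mathbb{F}_q$ is obtained by base change to the quotient of $\mathrm{Spec}\,\overline{\mathbb{F}}_q$ by the integral powers of Frobenius \cite{L1,Geisser}. This base change leaves the cohomology of torsion sheaves alone, and replaces the groups $\Q/\Z$ in the \'etale cohomology of $\Z$ and $\Gm$ by lattices. The class number formula, the Artin--Tate formula and the formula of Birch and Swinnerton-Dyer become statements about Euler characteristics \cite{L1,Geisser,GS}. Lichtenbaum \cite{L2} conjectured that a similar topology exists for all arithmetic schemes.

For a number ring and the sheaf $\Z$, he proposed a definition based on the Weil group. Its cohomology is too large in degrees $\geq4$ \cite{Flach}. Morin \cite{Morin} then described by a list of axioms what the correct topos should look like. Clausen \cite{Clausen} has recently removed the unwanted cohomology by adding higher homotopy groups to the Weil group.

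These constructions are designed for constant or topological coefficients. For $\Gm=\Z(1)[1]$ and for the other motivic complexes, the expected cohomology groups have been defined by Flach and Morin \cite{FM}, by means of a cone built from Artin--Verdier duality. For an arithmetic surface at $s=1$, their special value conjecture is equivalent to that of Birch and Swinnerton-Dyer \cite{FS}. To our knowledge, no topology was known in which $\Gm$ itself, or an abelian variety, has cohomology of this kind.

The aim of this paper is to construct one. Let $F$ be a number field and $X=\mathrm{Spec}\,\cO_F$. We define a tower $W=(W_n)$ of smooth higher Artin stacks over $X$, which takes the place of the Frobenius quotient. For $\cX$ separated of finite type over $X$, we let $\cX_W$ be the limit of the big \'etale topoi of the stacks $\cX\times_XW_n$. This higher topos is functorial in $\cX$, and every commutative group scheme over $\cX$ defines a sheaf on it.

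\begin{thm}\label{main}
There exists a tower $W$ with the following properties.
\begin{itemize}
\item For any $\cX$ and any torsion sheaf $\cF$, one has $H^j(\cX_W,\cF)=H^j(\cX_{et},\cF)$.
\item If $M$ is a $\Z$-constructible sheaf on $X$, or the connected N\'eron model of a torus over $F$, then all the groups $H^j(X_W,M)$ are finitely generated.
\item If $M$ is the connected N\'eron model of an abelian variety $A$ over $F$, then $H^j(X_W,M)$ is finitely generated for $j\neq1$. The group $H^1(X_W,M)$ is finitely generated if and only if $\Sha(A)$ is finite.
\item If $\cX$ is a regular connected surface, proper and flat over $X$, then $H^j(\cX_W,\Gm)$ is finitely generated for $j\neq2$. The group $H^2(\cX_W,\Gm)$ is finitely generated if and only if $\Br(\cX)$ is finite.
\item Assume that $F$ is totally imaginary. Then the groups in the last three items vanish for $j\geq5$, one has $H^2(X_W,\Gm)=\Z$, and the cup product
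$$\RG(X_W,\Z)\otimes^L\RG(X_W,\Gm)\longrightarrow\Z[-2]$$
is a perfect pairing. If $\Sha(A)$ is finite, the Euler characteristic of the connected N\'eron model of $A$, formed with the height pairing, is
$$\frac{|\Sha(A)|\cdot\mathrm{Reg}(A)\cdot\prod_vc_v}{|A(F)_{tors}|\cdot|A^\vee(F)_{tors}|}.$$
\end{itemize}
\end{thm}

The construction of $W$ assumes no conjecture. One may take $F=\Q$, so that one tower serves for all arithmetic surfaces.

The method is to kill divisible cohomology classes one at a time, by passing to torsors under Eilenberg--MacLane stacks. The difficulty is that the coefficient sheaves interact. Killing a class with values in a lattice or in an abelian variety creates new classes in $H^2(\Gm)$. Each of these has an invariant in $\widehat{\Z}$ which no later step can alter, so the invariants have to be kept in $\Z$. For this purpose we carry a trace map $\RG(\Gm)\rightarrow\Z[-2]$ along the construction. The duality theorems recalled in Section 3 show that each torsor can be twisted so that the trace extends to it (Proposition \ref{step}). The tower is built in Section 4 and its cohomology is computed in Section 5.

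Killing cohomology by a Postnikov tower is Serre's method, and we take from Clausen the idea of using it in the Weil-\'etale setting. Gerbes banded by pro-tori, whose cohomology with values in a torus produces the lattices of Tate--Nakayama duality, were studied over global fields by Kottwitz \cite{Kottwitz}. The Euler characteristic formula is the analogue of the one proved by Geisser and Suzuki \cite{GS} over function fields.

Theorem \ref{main} falls short of Lichtenbaum's full conjecture in several respects. We obtain a higher topos rather than an ordinary one, and it depends on choices. We construct neither archimedean fibres nor the flow required in \cite{Morin}, so the height pairing is not obtained as a cup product. We do not treat $\Z(n)$ for $n\neq0,1$, or the sheaf $\Z$ in dimension two. No new case of the finiteness of $\Sha$ is proved.

\section{Preliminaries}

\subsection{Complexes of abelian groups}

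For an abelian group $B$ we write $B^D=\Hom(B,\Q/\Z)$, $TB=\Hom(\Q/\Z,B)$ and $B_\Q=B\otimes\Q$. The maximal divisible subgroup is $B_{div}$. We say that $B$ is \emph{reduced} if $B_{div}=0$, and \emph{almost divisible} if $B/B_{div}$ is finite. In the second case $\Ext^1(\Q/\Z,B)=B/B_{div}$. Recall that $\Ext^1(\Q,\Z)=\widehat\Z/\Z$ is a $\Q$-vector space.

Let $C$ be an object of the derived category of abelian groups. Every homomorphism $\Q\rightarrow H^i(C)$ is induced by a morphism $\Q[-i]\rightarrow C$. The \emph{completion} of $C$ is $\widehat C=R\Hom(\Q/\Z,C)[1]$. There are exact sequences
\begin{gather}
0\rightarrow H^j(C)_{div}\rightarrow H^j(C)\rightarrow H^j(\widehat C),\label{div}\\
0\rightarrow\Ext^1(\Q/\Z,H^j(C))\rightarrow H^j(\widehat C)\rightarrow TH^{j+1}(C)\rightarrow0.\label{compl}
\end{gather}
If the $H^j(C)$ are $\Q$-vector spaces, then $\widehat C=0$. If they are finitely generated, then $H^j(\widehat C)=H^j(C)\otimes\widehat\Z$.

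\subsection{Elementary sheaves}\label{elem}

Unless otherwise stated, a \emph{sheaf} is an abelian sheaf on the site of smooth separated $X$-schemes of finite type, with the \'etale topology. A sheaf on the small site $X_{et}$ is identified with the \'etale algebraic space which represents it. We denote by $\eta:\mathrm{Spec}\,F\rightarrow X$ and $i_v:\mathrm{Spec}\,k(v)\rightarrow X$ the generic point and the closed points. A \emph{lattice} over a field is a free $\Z$-module of finite rank with a continuous Galois action.

\begin{defn}
A sheaf $M$ is \emph{elementary} if it is of one of the following types.
\begin{itemize}
\item[(P)] $M=i_{v*}L$, where $L$ is a lattice over $k(v)$.
\item[(L)] $M=\eta_*L$, where $L$ is a lattice over $F$.
\item[(T)] $M$ is the identity component of the N\'eron model of a torus over $F$.
\item[(A)] $M$ is the identity component of the N\'eron model of an abelian variety over $F$.
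\end{itemize}
We set $c(M)=3$ for type \emph{(L)} and $c(M)=2$ for the other types.
\end{defn}

The first two types are $\Z$-constructible. The last two are smooth separated group schemes of finite type with connected fibres \cite{BLR}, and $\Gm$ is of type (T).

We call $M$ \emph{simple} if the underlying lattice, torus or abelian variety is simple up to isogeny. There are countably many simple sheaves up to isomorphism. Complete reducibility gives two facts.
\begin{itemize}
\item[(S1)] For $M$ elementary, some nonzero multiple of $\mathrm{Id}_M$ factors through a finite sum of simple sheaves of the same type.
\item[(S2)] If $M$ is simple, $N$ has the same type and $g:M\rightarrow N$ is nonzero, then $g'g$ is a nonzero integer for some $g':N\rightarrow M$.
\end{itemize}

\subsection{Nilpotent stacks}

We use higher topoi as in \cite{HTT} and higher Artin stacks as in \cite{TV}. For $M$ elementary, the Eilenberg--MacLane stack $K(M,i)$ is a smooth Artin stack over $X$ which classifies $H^i(-,M)$. A \emph{step} over a stack $Y$ is the fibre $Y'\rightarrow Y$ of a morphism $Y\rightarrow K(M,i)$, with $M$ elementary and $i\geq2$. It is a torsor under $K(M,i-1)$.

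A stack is \emph{nilpotent} if it is obtained from $X$ by finitely many steps. Such a stack $Y$ is smooth over $X$, so its cohomology on the big \'etale site can be computed on the smooth site. Its sheaf of connected components is the final sheaf. Hence
\begin{equation}\label{H0}
H^0(Y,\cF)=H^0(X,\cF)\quad\mbox{for any sheaf }\cF.
\end{equation}

Let us say that a morphism $g$ of stacks is \emph{tidy} if the functors $R^jg_*$, on abelian sheaves for the big \'etale topology, commute with filtered colimits after any base change. This property is local on the target, and stable under composition and base change.

\begin{lem}\label{tidy}
Let $M$ be elementary and $k,n\geq1$. Then $K(M,k)\rightarrow X$ is tidy, and so is multiplication by $n$ on $K(M,k)$. If $Y$ is nilpotent, then $H^j(Y,-)$ commutes with filtered colimits of sheaves, and $H^j(Y,M)$ is countable.
\end{lem}

\begin{proof}
Let $U$ be an $X$-scheme of finite type. We show that cohomology on $K(M,k)\times U$ commutes with filtered colimits.

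Let $B$ be a commutative group algebraic space of finite presentation. For $k\geq0$, the iterated bar construction presents $K(B,k)\times U$ by the noetherian algebraic spaces $B^r\times U$, and the descent spectral sequence gives the claim for $B$. This covers the types (T) and (A).

Now let $M$ be $\Z$-constructible. Cohomology on $K(M,1)\times U$ is $\Ext^j_{\Z[M]}(\Z,-)$. For $V$ \'etale of finite type over $U$, the module $\Z[M]\otimes\Z[V]$ on $U_{et}$ is noetherian. Indeed, on a finite \'etale cover of each stratum of a finite stratification of $U$, it becomes the constant sheaf given by a finitely generated module over a noetherian ring (see \cite[IX.2]{SGA4}). So $\Z$ has a resolution by such modules, and
$$\Ext^j_{\Z[M]}(\Z[M]\otimes\Z[V],-)=H^j(V,-).$$
This proves the claim for $k=1$. For $k\geq2$, use the bar construction with terms $K(M^r,k-1)$.

The fibre of multiplication by $n$ is $K(M/nM,k-1)$ for the types (P) and (L). For the other types it is a $K(M,k-1)$-torsor over $K(M,k)$. In both cases it is tidy over $X$ by the above.

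The same arguments apply on the smooth site. Using the Leray spectral sequences of the steps, they show that $H^j(Y,-)$ commutes with filtered colimits. They also show that each higher direct image preserves countability of the groups of sections, because \'etale cohomology of schemes of finite type over $\Z$ does.
\end{proof}

\subsection{The topos of a tower}

\begin{defn}
A \emph{tower} is a sequence $Y=(Y_0\leftarrow Y_1\leftarrow\cdots)$ of nilpotent stacks and tidy morphisms. We set $\RG(Y,\cF)=\varinjlim\RG(Y_n,\cF)$. For $f:\cX\rightarrow X$ separated of finite type, we denote by $\cX_Y$ the limit of the big \'etale topoi of the stacks $\cX\times_XY_n$.
\end{defn}

For a morphism of stacks or of towers $Y'\rightarrow Y$, we write $\RG(Y,Y';\cF)$ for the fibre of $\RG(Y,\cF)\rightarrow\RG(Y',\cF)$, and $H^j(Y,Y';\cF)$ for its cohomology.

\begin{prop}\label{topos}
For any abelian sheaf $\cF$ on the big \'etale site of $\cX$, one has
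$$H^j(\cX_Y,\cF)=\varinjlim H^j(\cX\times_XY_n,\cF)=H^j(Y,Rf_*\cF).$$
\end{prop}

\begin{proof}
The argument is that of \cite[VI.8.7]{SGA4}. Let $g_{mn}$, for $m\geq n$, be the transition morphisms. By \cite[6.3.3.1]{HTT}, an object of $\cX_Y$ is a sequence $(E_n)$ with equivalences $g_{n+1,n*}E_{n+1}\simeq E_n$. By tidiness, the complexes $\cF_n=\varinjlim_mRg_{mn*}\cF$ form such a sequence. It has the universal property of the inverse image of $\cF$. Its global sections are $\RG(\cX\times_XY_0,\cF_0)$, and this functor commutes with the colimit, again by tidiness. The second equality is the Leray isomorphism.
\end{proof}

\section{Duality and the trace map}

\subsection{Homomorphisms and extensions}

\begin{lem}\label{ext}
Let $M$ be of type \emph{(P)}, \emph{(T)} or \emph{(A)}, and let $N$ be elementary.
\begin{enumerate}
\item If $M$ and $N$ have different types, then $\uHom(M,N)=0$.
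\item If $N$ is of type \emph{(L)}, then $\Ext^1(M,N)=0$.
\item The group $\Ext^1(M,\Gm)$ is $\Hom_{k(v)}(L,\Z)$ if $M=i_{v*}L$. It is $A^\vee(F)$ if $M$ comes from an abelian variety $A$.
\item If $M$ is of type \emph{(T)}, then $\uHom(M,\Gm)$ is of type \emph{(L)} and $H^0(X,\uExt^1(M,\Gm))$ is torsion.
\end{enumerate}
\end{lem}

\begin{proof}
A homomorphism from a group with connected fibres to an \'etale group is zero. Over a smooth base, a homomorphism to a sheaf of type (L), (T) or (A) is determined by its generic fibre. There are no nonzero homomorphisms between tori and abelian varieties. This gives (1).

By adjunction, $\Ext^1(M,\eta_*G)$ injects into $\Ext^1(M_F,G)$. An extension of a connected algebraic group by a lattice is split by its identity component. This gives (2).

For the rest we use the exact sequence
$$0\rightarrow\Gm\rightarrow\eta_*\Gm\rightarrow\bigoplus_vi_{v*}\Z\rightarrow0.$$
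It gives (3) for type (P), since $M_F=0$. If $M$ has connected fibres, it shows that $\uHom(M,\Gm)=\eta_*\uHom(M_F,\Gm)$, and that $\Ext^1_U(M,\Gm)$ injects into $\Ext^1_{U_F}(M_F,\Gm)$ for $U$ \'etale over $X$. For a torus the latter group is $H^1$ of the character lattice, so (4) follows. For an abelian variety and $U=X$ it is $A^\vee(F)$, and the injection is onto because the Poincar\'e biextension extends when one of the two factors has connected fibres \cite[VIII.7.1]{SGA7}.
\end{proof}

\subsection{The \'etale cohomology of elementary sheaves}

By class field theory, the sum of the local invariants identifies $H^3(X,\Gm)$ with $\Q/\Z$ if $F$ is totally imaginary, and with $\Q/\frac12\Z$ otherwise. Multiplying by $2$ in the second case, we get $H^3(X,\Gm)\simeq\Q/\Z$. Since $\Q/\Z$ is injective, this defines the first arrow of the \emph{trace map}
$$t_X:\RG(X,\Gm)\longrightarrow\Q/\Z[-3]\longrightarrow\Z[-2].$$

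\begin{defn}
We set $d(M)=2$ for the types \emph{(P)} and \emph{(A)}, and $d(M)=3$ for the types \emph{(L)} and \emph{(T)}. We put $M^*=\Ext^{3-d(M)}(M,\Gm)$, and we denote by
$$\beta:H^{d(M)}(X,M)\longrightarrow(M^*)^D$$
the map given by the Yoneda product. We call $M$ \emph{exceptional} if it comes from an abelian variety whose Tate--Shafarevich group is infinite.
\end{defn}

The next statement collects the classical duality theorems in the form that we need.

\begin{prop}\label{dual}
Let $M$ be elementary and $d=d(M)$.
\begin{enumerate}
\item The groups $H^0(X,M)$ and $M^*$ are finitely generated.
\item For $j\neq0,d$, the group $H^j(X,M)$ is finite, unless $j=1$ and $M$ is exceptional. In that case it is an infinite torsion group.
\item The map $\beta$ has finite cokernel and almost divisible kernel. The kernel is finite unless $M$ is exceptional.
\end{enumerate}
\end{prop}

\begin{proof}
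For type (P), this is the duality between $H^2(k(v),L)$ and $\Hom_{k(v)}(L,\Z)$. Here we use that $H^2(k(v),\Z)\rightarrow H^3(X,\Gm)$ is onto with kernel of order at most $2$.

For type (L), we apply Artin--Verdier duality \cite[II.3.1]{ADT}. For $r=0,1$, the group $\Ext^r_{X_{et}}(M,\Gm)$ is finitely generated, and its dual is $H^{3-r}(X,M)$ up to finite groups coming from the real places. The groups in degrees $\geq4$ are finite. The group $H^1(X,M)\subset H^1(F,L)$ is finite. If $L$ is a permutation lattice, then $H^2(X,M)$ is finite by the finiteness of class groups. Any $L$ is a factor of a permutation lattice up to isogeny, so $H^2(X,M)$ has finite exponent, and is therefore finite.

Let $M$ be of type (T) or (A), with generic fibre $G$. Put $\Phi_v=G(F_v)/M(\cO_v)$. Lang's theorem gives $H^j(\cO_v,M)=0$ for $j\geq1$. The localization sequence therefore reads
\begin{multline}\label{loc}
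0\rightarrow H^0(X,M)\rightarrow G(F)\rightarrow\bigoplus_v\Phi_v\rightarrow H^1(X,M)\rightarrow H^1(F,G)\\
\rightarrow\bigoplus_vH^1(F_v,G)\rightarrow H^2(X,M)\rightarrow H^2(F,G)\rightarrow\bigoplus_vH^2(F_v,G)\rightarrow\cdots
\end{multline}
where $v$ runs over the finite places. Let $\lambda^j$ be the localization map on $H^j(F,G)$, with the real places included. Including them changes kernels and cokernels only by finite groups.

If $G$ is a torus, then $G(F)\rightarrow\bigoplus\Phi_v$ has finitely generated kernel and finite cokernel, by the unit theorem and the finiteness of the class number of $G$. By \cite[I.4.20, I.4.21]{ADT}, the kernels of $\lambda^1$ and $\lambda^2$ and the cokernel of $\lambda^1$ are finite, the cokernel of $\lambda^2$ is $\Hom(G,\Gm)^D$, and $H^j(F,G)$ is finite for $j\geq3$.

If $G=A$ is an abelian variety, then $A(F)$ is finitely generated, $\bigoplus\Phi_v$ is finite, and $\ker\lambda^1=\Sha(A)$. For $j\geq2$, the groups $H^j(F_v,A)$ vanish at the finite places and $H^j(F,A)$ is finite \cite[I.3, I.6]{ADT}. The sum of the local Tate pairings identifies the cokernel of $\lambda^1$ with the Pontryagin dual of the compact Selmer group of $A^\vee$ \cite{GT}. That group is an extension of $T\Sha(A^\vee)$ by $A^\vee(F)\otimes\widehat\Z$. The dual of $T\Sha(A^\vee)$ is divisible, and vanishes if $\Sha(A)$ is finite. The proposition follows from (\ref{loc}).
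\end{proof}

\begin{cor}\label{tate}
The group $H^d(X,M)$ is almost divisible. The map
$$T\beta:TH^d(X,M)\longrightarrow\Hom(M^*,\widehat\Z)$$
has finite cokernel, and is injective unless $M$ is exceptional. Its composition with the projection to $\Hom(M^*,\widehat\Z/\Z)$ is surjective.
\end{cor}

\begin{proof}
The first two assertions follow from Proposition \ref{dual}, since the cokernel of $T\beta$ embeds in $\Ext^1(\Q/\Z,\ker\beta)$. The image of the composition has finite index in a $\Q$-vector space, so it is the whole space.
\end{proof}

\section{Construction of the Weil-\'etale topos}

\subsection{The tower attached to a divisible class}

Let $Y$ be a tower, let $M$ be elementary and let $i\geq c(M)$. Consider a morphism
$$\xi:\Q[-i]\longrightarrow\RG(Y,M).$$
We write $\xi(q)\in H^i(Y,M)$ for the image of $q\in\Q$. The group $\Q$ is the telescope of the groups $\frac1{n!}\Z$. So, after passing to a subsequence of $Y$, the morphism $\xi$ is given by maps $x_n:Y_n\rightarrow K(M,i)$ and by homotopies $(n+1)x_{n+1}\simeq x_n$ on $Y_{n+1}$.

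Let $Y_n'$ be the fibre of $x_n$. The homotopies give morphisms
$$Y'_{n+1}\longrightarrow Y'_n\times_{Y_n}Y_{n+1}\longrightarrow Y'_n.$$
Locally on $Y_{n+1}$, the first one is multiplication by $n+1$ on $K(M,i-1)$. By Lemma \ref{tidy} we obtain a tower $Y'=Y(\xi)$ over $Y$. The tautological trivialization of $x_n$ on $Y'_n$ defines a class $u_n\in H^i(Y_n,Y'_n;M)$. Together with the homotopies, these trivializations define a lift
$$u:\Q[-i]\longrightarrow\RG(Y,Y';M)$$
of $\xi$. In particular $\xi(1)$ dies on $Y'$.

\begin{lem}\label{rel}
Let $\cF$ be any sheaf.
\begin{enumerate}
\item All the groups $H^j(Y,Y';\cF)$ are $\Q$-vector spaces.
\item They vanish for $j<i$. The map $g\otimes q\mapsto g(u(q))$ is an isomorphism
$$\Hom(M,\cF)_\Q\simeq H^i(Y,Y';\cF).$$
\item If $i=2$ and $N$ is of type \emph{(L)}, then $H^3(Y,Y';N)=0$.
\item Assume that $H^1(Y,N)$ is torsion for all $N$ of type \emph{(L)}. If $i\neq d(M)$, then $H^3(Y,Y';\Gm)=0$. If $i=d(M)$, then $e\otimes q\mapsto e(u(q))$ is an isomorphism
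$$M^*_\Q\simeq H^3(Y,Y';\Gm).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Considering the kernel and the cokernel of a prime $\ell$ on $\cF$, we see that it is enough to prove that the groups vanish when $\ell\cF=0$.

For an abelian group $B$, the homology $H_*(K(B,i-1),\mathbb{F}_\ell)$ is a connected graded Hopf algebra. Multiplication by $n$ on $B$ induces the $n$-th convolution power of the identity. Write $\mathrm{Id}=\epsilon+I$, where $\epsilon$ is the unit of the convolution ring and $I$ is the projection on positive degrees. Then $\mathrm{Id}^{*\ell^a}=\epsilon+I^{*\ell^a}$, and $I^{*r}$ vanishes in degrees $<r$. So multiplication by $\ell^a$ is zer in the degrees $b$ with $0<b<\ell^a$.

Let $\mathcal{H}_{b,n}$ be the $b$-th homology sheaf of $Y'_n\rightarrow Y_n$ with coefficients in $\mathbb{F}_\ell$. Looking at stalks, we find that for $b>0$ the transition map from $\mathcal{H}_{b,m}$ to the inverse image of $\mathcal{H}_{b,n}$ is zero for $m$ large. The assertion follows by passing to the colimit in the spectral sequences
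$$\Ext^a_{Y_n,\mathbb{F}_\ell}(\mathcal{H}_{b,n},\cF)\Rightarrow H^{a+b}(Y'_n,\cF).$$

(2) Let $C_n$ be the cone of $\Z[Y'_n]\rightarrow\Z$, a complex of sheaves on $Y_n$. Then $\RG(Y_n,Y_n';\cF)=R\Hom_{Y_n}(C_n,\cF)$. The first nonzero homology sheaf of $C_n$ lies in degree $i$, and $u_n:C_n\rightarrow M[i]$ identifies it with $M$. Hence the relative cohomology vanishes for $j<i$. In degree $i$ it is $\Hom_{Y_n}(M,\cF)$, which is $\Hom(M,\cF)$ by (\ref{H0}). Since $u_n$ maps to $(n+1)u_{n+1}$, the colimit is $\Hom(M,\cF)_\Q$.

(3) and (4). For $i\geq3$, assertion (4) follows from (2) and Lemma \ref{ext}(1). So let $i=2$. Then $M$ is not of type (L). Let $N$ be either $\Gm$ or a sheaf of type (L).

The homology of $C_n$ in degree $3$ is $\wedge^2M$. So there is an exact sequence
$$0\rightarrow\Ext^1_{Y_n}(M,N)\rightarrow H^3(Y_n,Y'_n;N)\rightarrow\Hom(\wedge^2M,N).$$
By Lemma \ref{ext}, the sheaf $\uHom(M,N)$ is zero or of type (L). Therefore $\Hom(M,\uHom(M,N))=0$, and the last term vanishes. By (\ref{H0}), the local-to-global spectral sequence gives an exact sequence
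\begin{multline*}
0\rightarrow H^1(Y_n,\uHom(M,N))\rightarrow\Ext^1_{Y_n}(M,N)\\
\rightarrow H^0(X,\uExt^1(M,N))\rightarrow H^2(Y_n,\uHom(M,N)).
\end{multline*}
If $\uHom(M,N)=0$, then $\Ext^1_{Y_n}(M,N)=\Ext^1(M,N)$, and the colimit is $\Ext^1(M,N)_\Q$. With Lemma \ref{ext}(2), this proves (3). It also proves (4) for the types (P) and (A). For $M$ of type (T) and $N=\Gm$, the colimit is torsion by the hypothesis and Lemma \ref{ext}(4), so it vanishes by (1).
\end{proof}

\subsection{Admissible towers}

\begin{defn}
An \emph{admissible tower} is a tower $Y$, together with a morphism $t:\RG(Y,\Gm)\rightarrow\Z[-2]$, such that the following holds.
\begin{itemize}
\item[(a)] For any sheaf $\cF$, the groups $H^j(X,Y;\cF)$ are $\Q$-vector spaces.
\item[(b)] The restriction of $t$ to $\RG(X,\Gm)$ is $t_X$.
\item[(c)] For $N$ of type \emph{(L)}, one has $H^1(Y,N)=H^1(X,N)$.
\item[(d)] For $N$ elementary and not exceptional, $H^{c(N)-1}(Y,N)$ is reduced.
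\end{itemize}
\end{defn}

By Proposition \ref{dual}, the constant tower $(X,t_X)$ is admissible. Condition (a) says that $\RG(Y,\cF)$ and $\RG(X,\cF)$ have the same completion. Condition (c) implies the hypothesis of Lemma \ref{rel}(4).

\begin{prop}\label{step}
Let $(Y,t)$ be admissible, let $M$ be simple and let $i\geq c(M)$. For any nonzero $x\in H^i(Y,M)_{div}$, there exists $\xi$ with $\xi(1)=x$ such that $t$ extends to $Y(\xi)$ and makes it an admissible tower.
\end{prop}

\begin{proof}
Since $x$ lies in a divisible subgroup, there exists $\xi$ with $\xi(1)=x$. Put $Y'=Y(\xi)$. We first check that (a), (c) and (d) hold for any such $\xi$.

Condition (a) follows from Lemma \ref{rel}(1). Let $N$ be elementary and put $k=c(N)-1$. By Lemma \ref{rel}(2),(3) and Lemma \ref{ext}(1), the group $H^j(Y,Y';N)$ vanishes for $j\leq k$. This gives (c). By the same lemmas, $H^{k+1}(Y,Y';N)$ vanishes unless $M$ has the type of $N$ and $i=k+1$. In that remaining case we have an exact sequence
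$$0\rightarrow H^k(Y,N)\rightarrow H^k(Y',N)\rightarrow\Hom(M,N)_\Q\rightarrow H^i(Y,N),$$
whose last map is $g\otimes q\mapsto g(\xi(q))$. Suppose that its kernel contains a line $\Q g$, with $g\in\Hom(M,N)$ nonzero. By (S2), a nonzero integer then kills the divisible group $\xi(\Q)$. This forces $\xi(\Q)=0$, which is impossible since $x\neq0$. So the kernel is reduced, and (d) follows.

It remains to extend $t$. This is possible if and only if $t$ vanishes on $\RG(Y,Y';\Gm)$. That complex has $\Q$-vector spaces as cohomology groups, so
$$\Hom(\RG(Y,Y';\Gm),\Z[-2])=\Ext^1(H^3(Y,Y';\Gm),\Z).$$
By Lemma \ref{rel}(4), this group is zero if $i\neq d(M)$. If $i=d(M)$, it is $\Hom(M^*,\widehat\Z/\Z)$. The obstruction is then the homomorphism $o(\xi)$ which sends $e\in M^*$ to the class in $\Ext^1(\Q,\Z)$ of the composition
$$\Q[-i]\stackrel{\xi}{\longrightarrow}\RG(Y,M)\stackrel{e}{\longrightarrow}\RG(Y,\Gm)[3-i]\stackrel{t}{\longrightarrow}\Z[1-i].$$
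It is additive in $\xi$.

Let $\tau\in TH^i(X,M)$. Choose a morphism $\xi_\tau:\Q[-i]\rightarrow\RG(X,M)$ inducing $\Q\rightarrow\Q/\Z\stackrel{\tau}{\rightarrow}H^i(X,M)$, and pull it back to $Y$. Then $\xi_\tau(1)=0$. By (b) and the definition of $t_X$, the class $o(\xi_\tau)(e)$ is, up to a fixed sign, the image of $T\beta(\tau)(e)$ in $\widehat\Z/\Z$. By Corollary \ref{tate}, we can choose $\tau$ with $o(\xi_\tau)=-o(\xi)$. Then $\xi+\xi_\tau$ has the required properties.
\end{proof}

\subsection{Passage to the limit}

\begin{thm}\label{limit}
There exists an admissible tower $(W,t)$ such that $H^i(W,M)$ is reduced for every elementary $M$ and every $i\geq c(M)$.
\end{thm}

\begin{proof}
We construct admissible towers $X=Y^0\leftarrow Y^1\leftarrow\cdots$ with compatible traces. For each $m$, consider the triples $(M,i,x)$ with $M$ simple, $i\geq c(M)$ and $x\in H^i(Y^m,M)_{div}$. By Lemma \ref{tidy} there are countably many of them. So we can schedule the triples, for all $m$, in such a way that each is treated at some stage $m'\geq m$. To treat a triple, we apply Proposition \ref{step} to the image of $x$ in $H^i(Y^{m'},M)$. If this image is zero we set $Y^{m'+1}=Y^{m'}$.

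Each term of $Y^{m+1}$ maps to a term of $Y^m$ by a tidy morphism. For a sequence $(n_m)$ which grows fast enough, the stacks $W_m=Y^m_{n_m}$ therefore form a tower, and
$$\RG(W,\cF)=\varinjlim_m\RG(Y^m,\cF).$$
Conditions (a) and (c) pass to this colimit. By the Milnor exact sequence, the traces are induced by a morphism $t$ on $\RG(W,\Gm)$, which gives (b).

By (a), all the complexes $\RG(Y^m,\cF)$ and $\RG(W,\cF)$ have the same completion. Hence (\ref{div}) shows that
$$H^j(W,\cF)_{div}=\varinjlim_mH^j(Y^m,\cF)_{div}.$$
This proves (d). It also proves the theorem for $M$ simple, since each element of the right-hand side has been killed. For general $M$, it follows from (S1) that $H^i(W,M)_{div}$ is killed by a nonzero integer, so it is zero.
\end{proof}

We fix such a tower $W$ for the rest of the paper.

\section{Cohomology}

\subsection{Torsion sheaves and elementary sheaves}

\begin{prop}\label{tors}
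If $\cF$ is a torsion sheaf, then $\RG(W,\cF)=\RG(X,\cF)$. For $\cX$ separated of finite type over $X$ and $\cF$ a torsion sheaf on $\cX$, one has $H^j(\cX_W,\cF)=H^j(\cX_{et},\cF)$.
\end{prop}

\begin{proof}
The groups $H^j(X,W;\cF)$ are torsion by Lemma \ref{tidy}, and they are $\Q$-vector spaces by (a). So they vanish. The second assertion follows from Proposition \ref{topos}, since the sheaves $R^jf_*\cF$ are torsion.
\end{proof}

\begin{thm}\label{fg}
Let $M$ be elementary and $d=d(M)$. Then $H^0(W,M)=H^0(X,M)$, and $H^j(W,M)$ is finite for $j\neq0,d-1$. If $M$ is not exceptional, then the map
$$H^{d-1}(W,M)\longrightarrow\Hom(M^*,\Z),\qquad y\longmapsto(e\mapsto t(ey))$$
has finite kernel and finite cokernel. If $M$ is exceptional, then $H^1(W,M)$ is not finitely generated.
\end{thm}

\begin{proof}
The assertion on $H^0$ is (\ref{H0}). Let $\widehat H^j$ be the cohomology of the common completion of $\RG(X,M)$ and $\RG(W,M)$. Let $j\geq1$, and assume that $j\neq1$ if $M$ is exceptional. By Theorem \ref{limit} and conditions (c) and (d), the group $H^j(W,M)$ is reduced. By (\ref{div}), it embeds in $\widehat H^j$.

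We apply (\ref{compl}) to $\RG(X,M)$, using Proposition \ref{dual} and Corollary \ref{tate}. For $j\geq1$ and $j\neq d-1$, we find that $\widehat H^j$ is finite. If $M$ is not exceptional, we also find that
\begin{equation}\label{hat}
\widehat H^{d-1}\longrightarrow TH^d(X,M)\stackrel{T\beta}{\longrightarrow}\Hom(M^*,\widehat\Z)
\end{equation}
has finite kernel and cokernel. The map (\ref{hat}) is the one induced by the completions of the morphisms $t_X\circ e$, up to sign. By (b), its restriction to $H^{d-1}(W,M)$ is the map of the statement. That map therefore has finite kernel. It follows that all the groups $H^j(W,M)$ are finitely generated. Hence $H^{d-1}(W,M)\otimes\widehat\Z=\widehat H^{d-1}$, and the cokernel is finite.

Finally, $H^1(X,\cF)\rightarrow H^1(W,\cF)$ is injective for any sheaf, by Lemma \ref{rel}(2). If $M$ is exceptional, then $H^1(W,M)$ contains an infinite torsion group.
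\end{proof}

\begin{cor}\label{constr}
If $\cF$ is $\Z$-constructible, then all the groups $H^j(X_W,\cF)$ are finitely generated.
\end{cor}

\begin{proof}
The \'etale cohomology of a constructible torsion sheaf is finite in each degree \cite[II.3]{ADT}, so Proposition \ref{tors} applies to the torsion subsheaf of $\cF$. If $\cF$ is torsion-free, the kernel and the cokernel of $\cF\rightarrow\eta_*\eta^*\cF$ are supported at finitely many closed points. They are extensions of sums of sheaves of type (P) by finite sheaves. We conclude by Theorem \ref{fg}.
\end{proof}

\subsection{Number rings}

In this subsection and the next, $F$ is totally imaginary. Then $X$ has cohomological dimension $3$ for torsion sheaves. By Proposition \ref{tors}, the group $H^j(W,\cF)/n$ embeds in $H^j(X,\cF\otimes^L\Z/n)$. So $H^j(W,\cF)$ vanishes for $j\geq4$ whenever it is finitely generated.

We denote by $\mu_F$ the group of roots of unity in $F$.

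\begin{thm}\label{ring}
One has
$$H^j(X_W,\Gm)=\cO_F^\times,\ Cl(F),\ \Z,\ 0\quad\mbox{for }j=0,\ 1,\ 2\mbox{ and }j\geq3,$$
$$H^j(X_W,\Z)=\Z,\ 0,\ \mu_F^D,\ 0\quad\mbox{for }j=0,\ 1,\ 3\mbox{ and }j\geq4,$$
and an exact sequence
$$0\rightarrow Cl(F)^D\rightarrow H^2(X_W,\Z)\rightarrow\Hom(\cO_F^\times,\Z)\rightarrow0.$$
The cup product followed by $t$ is a perfect pairing between $\RG(X_W,\Z)$ and $\RG(X_W,\Gm)$, with values in $\Z[-2]$.
\end{thm}

\begin{proof}
In degrees $0$ to $3$, the \'etale cohomology of $\Gm$ is $\cO_F^\times$, $Cl(F)$, $0$, $\Q/\Z$. That of $\Z$ is $\Z$, $0$, $Cl(F)^D$, $(\cO_F^\times)^D$. Both vanish in higher degrees \cite[II.2, II.3]{ADT}.

The groups in the statement are finitely generated by Theorem \ref{fg}, and the maps to $\Z$ and to $\Hom(\cO_F^\times,\Z)$ are those of that theorem. Since $\widehat\Z$ is faithfully flat over $\Z$, the asserted isomorphisms and the exact sequence can be checked after tensoring with $\widehat\Z$. There they follow from (\ref{compl}).

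Both complexes are perfect. Modulo $n$, the pairing is the Artin--Verdier pairing between $H^j(X,\Z/n)$ and $\Ext^{3-j}_{X_{et}}(\Z/n,\Gm)$, by (a) and (b). This is perfect for all $n$, hence so is the integral pairing.
\end{proof}

The groups $H^j(X_W,\Z)$ are those which \cite{L2} and \cite{Morin} obtain by truncation for the compactification of $X$. In the same way, the cohomology of $i_{v*}\Z$ is $\Z$ in degrees $0$ and $1$, as for the Weil group of $k(v)$.

\subsection{The formula of Birch and Swinnerton-Dyer}

Let $A$ be an abelian variety over $F$ with $\Sha(A)$ finite, and let $M$ be its connected N\'eron model. We put $c_v=|\Phi_v|$, and we let $\mathrm{Reg}(A)$ be the absolute value of the determinant of the N\'eron--Tate pairing between $A(F)$ and $A^\vee(F)$.

\begin{thm}\label{bsd}
One has $H^2(X_W,M)=(A^\vee(F)_{tors})^D$, $H^j(X_W,M)=0$ for $j\geq3$, and an exact sequence
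$$0\rightarrow H^1(X,M)\rightarrow H^1(X_W,M)\rightarrow\Hom(A^\vee(F),\Z)\rightarrow0.$$
Let $h:H^0(X_W,M)\otimes\mathbb{R}\simeq H^1(X_W,M)\otimes\mathbb{R}$ be given by the height pairing, and compute its determinant in integral bases. Then
$$\frac{|H^1(X_W,M)_{tors}|\cdot|\det h|}{|H^0(X_W,M)_{tors}|\cdot|H^2(X_W,M)|}
=\frac{|\Sha(A)|\cdot\mathrm{Reg}(A)\cdot\prod_vc_v}{|A(F)_{tors}|\cdot|A^\vee(F)_{tors}|}.$$
\end{thm}

\begin{proof}
There are no real places. So the proof of Proposition \ref{dual} shows that $\beta:H^2(X,M)\rightarrow A^\vee(F)^D$ is an isomorphism, and that $H^j(X,M)=0$ for $j\geq3$. The description of the groups follows as in Theorem \ref{ring}.

Let $I$ be the index of $H^0(X,M)$ in $A(F)$. The sequence (\ref{loc}) gives
$$|H^1(X,M)|=|\Sha(A)|\cdot\prod_vc_v\cdot I^{-1}.$$
Moreover
$$|\det h|=\mathrm{Reg}(A)\cdot I\cdot|H^0(X,M)_{tors}|\cdot|A(F)_{tors}|^{-1}.$$
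The formula follows.
\end{proof}

The conjecture of Birch and Swinnerton-Dyer thus states that the leading coefficient of $L(A,s)$ at $s=1$ is this Euler characteristic times the period of $A$.

\subsection{Arithmetic surfaces}

The field $F$ is again arbitrary. Let $f:\cX\rightarrow X$ be proper and flat, with $\cX$ regular, connected and of dimension two. Let $\cX\rightarrow X'=\mathrm{Spec}\,\cO_{F'}\rightarrow X$ be its Stein factorization, and let $C$ be the generic fibre. The Picard scheme $\Pic_{C/F}$ is an extension of the lattice $L=\mathrm{Ind}_{F'}^F\Z$ by an abelian variety $J$, the Weil restriction of the Jacobian of $C/F'$. We write $\mathcal{J}^0$ for the connected N\'eron model of $J$, and $P=R^1f_*\Gm$.

Let us call a sheaf \emph{negligible} if it is torsion and its restriction to $X_{et}$ is constructible. By Proposition \ref{tors}, the cohomology of a negligible sheaf on $W$ is finite in each degree.

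\begin{lem}\label{pic}
The sheaf $f_*\Gm$ is of type \emph{(T)}. For $j\geq2$, one has $\RG(W,R^jf_*\Gm)=0$. There are exact sequences
\begin{gather*}
0\rightarrow E\rightarrow P\rightarrow\eta_*\Pic_{C/F}\rightarrow N_1\rightarrow0,\\
0\rightarrow\eta_*J\rightarrow\eta_*\Pic_{C/F}\rightarrow\eta_*L\rightarrow N_2\rightarrow0,\\
0\rightarrow\mathcal{J}^0\rightarrow\eta_*J\rightarrow N_3\rightarrow0,
\end{gather*}
where the $N_i$ are negligible, and $E$ is $\Z$-constructible and supported at finitely many closed points.
\end{lem}

\begin{proof}
By flat base change, $f_*\Gm$ is the Weil restriction of $\Gm$ from $X'$ to $X$. This is the connected N\'eron model of $\mathrm{Res}_{F'/F}\Gm$.

For $S$ smooth over $X$, the scheme $\cX\times_XS$ is regular. So $R^jf_*\Gm$ is torsion for $j\geq2$ \cite[II.1.4]{Br}. Its restriction to $X_{et}$ vanishes by Artin's theorem \cite[III.3.2]{Br}. We conclude by Proposition \ref{tors}.

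Let $S$ be a strict henselization of a smooth $X$-scheme, and put $S'=S\times_XX'$. Then $S'$ is a finite product of regular local schemes, so $\Pic(S'_F)=0$. The map $\Pic(\cX\times_XS)\rightarrow\Pic(C\times_FS_F)$ is onto by regularity. Its kernel is the group of vertical divisors modulo the divisors of the units on $S'_F$. If $S$ lies over $v$, this is the free group on the geometric components of $\cX_v$, modulo the fibres of $\cX\rightarrow X'$ above $v$. It vanishes for almost all $v$. This describes $E$.

The group $\Pic(C\times_FS_F)$ embeds in $\Pic_{C/F}(S_F)$. The quotient is a subgroup of $\Br(S'_F)$, killed by the degree of any closed point of $C$. If $S$ is a strict henselization of $X$, then $\Br(S'_F)=0$. So $N_1$ is negligible.

A closed point of $C$ also shows that $N_2$ is killed by some integer $m>0$. It is then a quotient of $\eta_*L/m$, hence negligible. Finally $\eta_*J$ is the N\'eron model of $J$, and $N_3$ is its finite sheaf of components.
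\end{proof}

\begin{thm}\label{surf}
One has $H^0(\cX_W,\Gm)=\cO_{F'}^\times$ and $H^1(\cX_W,\Gm)=\Pic(\cX)$, and $\Br(\cX)$ embeds in $H^2(\cX_W,\Gm)$. The groups $H^j(\cX_W,\Gm)$ are finitely generated for $j\neq2$. They vanish for $j\geq5$ if $F$ is totally imaginary.

The group $H^2(\cX_W,\Gm)$ is finitely generated if and only if $\Br(\cX)$ is finite. In that case the ranks are
$$\mathrm{rank}\,H^j(\cX_W,\Gm)=r,\ \rho,\ \rho,\ r,\ 0\quad\mbox{for }j=0,\ 1,\ 2,\ 3\mbox{ and }j\geq4,$$
where $r$ is the rank of $\cO_{F'}^\times$ and $\rho$ is the rank of $\Pic(\cX)$.
\end{thm}

\begin{proof}
By Proposition \ref{topos} and Lemma \ref{pic}, there is a long exact sequence
\begin{multline}\label{leray}
\cdots\rightarrow H^j(W,f_*\Gm)\rightarrow H^j(\cX_W,\Gm)\rightarrow H^{j-1}(W,P)\\
\rightarrow H^{j+1}(W,f_*\Gm)\rightarrow\cdots
\end{multline}
For any sheaf $\cF$ and $j\leq1$, we have $H^j(X,W;\cF)=0$ by Lemma \ref{rel}(2). The $\Q$-vector space $H^2(X,W;f_*\Gm)$ lies between the finite groups $H^1(W,f_*\Gm)$ and $H^2(X,f_*\Gm)$, so it vanishes too. Hence $H^j(X,W;Rf_*\Gm)=0$ for $j\leq2$. This gives the first sentence of the theorem. Since $\Br(\cX)$ is torsion, it is finite as soon as $H^2(\cX_W,\Gm)$ is finitely generated.

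By Lemma \ref{pic}, Theorem \ref{fg} and Corollary \ref{constr}, the group $H^j(W,P)$ is finitely generated for $j\neq1$. It is also finitely generated for $j=1$ if $\Sha(J)$ is finite, and this holds when $\Br(\cX)$ is finite \cite[III.4]{Br}. Now (\ref{leray}) gives the assertions on finite generation. For $F$ totally imaginary, $H^j(W,P)$ and $H^j(W,f_*\Gm)$ vanish for $j\geq4$, which gives the vanishing for $j\geq5$.

Assume that $\Br(\cX)$ is finite. Let $e$ be the rank of $H^0(X,E)$ and $g$ that of $J(F)$. By Theorem \ref{fg}, the cohomology on $W$ of the sheaves above has the following ranks, and is finite in degrees $\geq3$:
$$\begin{array}{c|cccc}
&f_*\Gm&E&\mathcal{J}^0&\eta_*L\\\hline
H^0&r&e&g&1\\
H^1&0&e&g&0\\
H^2&1&0&0&r
\end{array}$$
Here we used $\Hom(\eta_*L,\Gm)=\cO_{F'}^\times$. The connecting maps with source in degree $0$ factor through \'etale cohomology groups of $X$ in positive degree, which are torsion. All the other connecting maps have finite source or finite target. So $H^j(W,P)$ has rank $e+g+1$, $e+g$ and $r$ for $j=0$, $1$ and $2$. By (\ref{leray}), the ranks of $H^j(\cX_W,\Gm)$ are $r$, $e+g+1$, $e+g+1$ and $r$. The second one equals $\rho$.
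\end{proof}

Theorem \ref{main} is the conjunction of Proposition \ref{tors}, Corollary \ref{constr} and Theorems \ref{fg}, \ref{ring}, \ref{bsd} and \ref{surf}.

\end{document}
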